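\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Cons}[Thm]{Construction}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Rems}[Thm]{Remarks}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\hU}{\widehat{\mathbb{U}}}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Orb}{\mathbf{O}}
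\newcommand{\br}{\mathfrak{br}}
\newcommand{\pic}{\mathfrak{pic}}
\newcommand{\gl}{\mathfrak{gl}_1}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Brc}{\Br^{\mathrm{c}}}
\newcommand{\op}{^{\mathrm{op}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{The Brauer group of the stable module category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of odd characteristic~$p$, we compute the Brauer group of the stable module category of every finite $p$-group, and of every finite group with noncyclic Sylow $p$-subgroups. It is finitely generated, has no $p$-torsion and can be infinite. For these groups, this answers a question of Balmer and Favi.
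\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a finite group and $k$ an algebraically closed field of characteristic~$p$. In tensor triangular geometry, the stable category $\stmod(kG)$ is treated as a category of sheaves on the variety $\Proj H^*(G,k)$. Its line bundles are the endotrivial modules. Their group $T(G)$ was computed for $p$-groups by Dade~\cite{dade}, Alperin~\cite{alp} and Carlson--Th\'evenaz~\cite{ct04,ct05}. For general~$G$, Grodal~\cite{gro} identified the kernel of restriction to a Sylow subgroup with the first cohomology of an orbit category.

After line bundles come Azumaya algebras. Balmer and Favi~\cite{bf} constructed a Mayer--Vietoris sequence of units and Picard groups, and asked whether it continues with Brauer groups. For tensor triangulated categories which come from $\infty$-categories, as $\stmod(kG)$ does, the answer is yes, by an argument of To\"en recalled in Proposition~\ref{descent-prop}. Their second question is the subject of this paper.

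\smallbreak
\noindent\textbf{Question\,:} What is the Brauer group $\Br(G)$ of the category $\stmod(kG)$\,?
\smallbreak

We know of no earlier computation of this group. There are two difficulties. First, derived Azumaya algebras are known to be \'etale locally trivial over connective rings~\cite{toen,ag}, but Tate cohomology is not connective. Compare the exotic classes found by Hopkins and Lurie~\cite{hl} in another periodic setting. Second, gluing Azumaya algebras involves infinitely many higher homotopies. The relevant line of the descent spectral sequence is complicated already in rank one, as noted in~\cite{vw}.

Let $\calA_{\geq2}(G)$ be the poset of elementary abelian $p$-subgroups of rank at least two. We denote by
$$
b(G)=\dim_\bbQ H^1\big(|\calA_{\geq2}(G)|/G,\ \bbQ\big)
$$
the first Betti number of its orbit space.

\begin{Thm*}[\textbf{Brauer groups of $p$-groups}, see Cor.\,\ref{pgroup-cor}]
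Let $p$ be odd and let $P\neq1$ be a finite $p$-group. Then $\Br(P)\simeq\bbZ/2$ if $P$ is cyclic, and $\Br(P)\simeq\bbZ^{b(P)}$ otherwise.
\end{Thm*}

For noncyclic~$P$, the classification of endotrivial modules says that $T(P)$ is free abelian, with rank the \emph{zeroth} Betti number of the same space. So our theorem is that classification one degree higher. For the extraspecial group of order~$p^5$ and exponent~$p$, it gives $\Br(P)\simeq\bbZ^{p^4}$.

\smallbreak

For general~$G$, let $\Orb(G)$ be the category of orbits $G/E$ with $E$ a nontrivial elementary abelian $p$-subgroup. In Construction~\ref{brc-cons} we define a ``combinatorial'' Brauer group $\Brc(G)$ by discarding the higher homotopies. It fits in an exact sequence of cohomology groups of this finite category\,:
\begin{equation}
\label{brc-eq}
{\lim}^0\, T\to H^2(\Orb(G),k^\times)\to\Brc(G)\to{\lim}^1\, T\to H^3(\Orb(G),k^\times)\,.
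\end{equation}

\begin{Thm*}[\textbf{Brauer groups of finite groups}, see Thm.\,\ref{main-thm}]
Let $p$ be odd and let $G$ have noncyclic Sylow $p$-subgroups. Then $\Br(G)$ embeds in $\Brc(G)$ with index a power of~$p$, and
$$
\Br(G)\simeq\bbZ^{b(G)}\oplus F\,,
$$
where $F$, the torsion subgroup of $\Brc(G)$, is finite of order prime to~$p$. If no maximal elementary abelian $p$-subgroup has rank two, then $F\simeq H^2(\Orb(G),k^\times)$.
\end{Thm*}

The first difficulty is resolved by the following result, valid at all primes.

\begin{Thm*}[\textbf{Dade's theorem for Azumaya algebras}, see Thm.\,\ref{dade-thm}]
If $E$ is an elementary abelian $p$-group of rank at least two, then $\Br(E)=0$.
\end{Thm*}

For the second one, we attach to each $p$-group~$P$ a spectrum $D(P)$, which measures the failure of descent for the higher units of Tate cohomology. Its groups $\pi_{-1}$ and $\pi_{-2}$ control the possible $p$-torsion in $T(P)$ and $\Br(P)$ respectively. We reduce the study of $D(P)$ to the groups in the next statement, which is the core of the paper.

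\begin{Thm*}[\textbf{Vanishing below the rank}, see Thm.\,\ref{vanish-thm}]
Let $p$ be odd and let $H$ be a group of exponent~$p$ whose commutator subgroup has order~$p$. Then $\pi_{-j}D(H)=0$ for every $j$ smaller than the $p$-rank of~$H$.
\end{Thm*}

The case $j=1$ gives a new proof, for odd~$p$, of the theorem of Carlson and Th\'evenaz~\cite{ct05} that $T(P)$ is detected on elementary abelian subgroups.

Two cases remain incomplete. For $p=2$ and $G$ of $2$-rank at least two, we determine $\Br(G)$ up to $2$-torsion of bounded exponent, and we show that it vanishes for $2$-groups with noncyclic center (Thm.\,\ref{allp-thm}). For $p$ odd and a general group with cyclic Sylow $p$-subgroups, we determine a subgroup of index at most two (Rems.\,\ref{final-rem}).

\smallbreak

Several ingredients are borrowed. Descent from an elementary abelian group to a torus is Mathew's approach to Dade's theorem~\cite{mat15}. The comparison of additive and multiplicative differentials follows Heard, Mathew and Stojanoska~\cite{ms,hms}, and we extend functors by Goodwillie calculus in the manner of Brantner and Mathew~\cite{bm}. The reduction in Section~\ref{defect-sect} is a spectrum-level form of a reduction made by Carlson and Th\'evenaz. The additive differentials in Section~\ref{extra-sect} are those studied by Tezuka and Yagita, see~\cite{yag}. Finally, the invariant first cohomology of $\calA_{\geq2}(P)$ already appears in Bouc's work~\cite{bouc}, as the obstruction group for gluing endo-permutation modules.

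\section{Basics about Brauer groups and descent}
\label{basics-sect}

We use the language of~\cite{ha}. The field $k$ is algebraically closed of characteristic~$p$, the order of~$G$ is divisible by~$p$, and ``rank'' of a finite group means $p$-rank. We write $k^{hG}$ for the cochains on~$BG$ and $k^{tG}$ for the Tate construction. For a $p$-group~$P$, the categories $\mathrm{D}^b(kP)$ and $\stmod(kP)$ are those of perfect modules over $k^{hP}$ and~$k^{tP}$, see~\cite{mat15}.

\begin{Def}
Let $\cat K$ be a small, rigid, idempotent complete, stably symmetric monoidal $\infty$-category. Let $\br(\cat K)$ be the connective spectrum of invertible $\cat K$-modules in small idempotent complete stable $\infty$-categories, and put $\Br(\cat K)=\pi_0\br(\cat K)$. We have $\tau_{\geq1}\br(\cat K)=\Sigma\pic(\cat K)$.

An invertible module~$\cat C$ has a generator~$M$, because the unit of $\cat C\otimes_{\cat K}\cat C^{-1}$ is built from finitely many elementary tensors. So $\cat C$ is the category of compact modules over $A=\End(M)$. As in~\cite{toen,ag}, invertibility means that $A$ is \emph{Azumaya}\,: it belongs to~$\cat K$, it generates $\cat K$ as a thick ideal, and $A\otimes A\op\to\End(A)$ is an equivalence. Its class is zero if and only if $A\simeq\End(N)$ for some $N\in\cat K$.
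\end{Def}

\begin{Prop}
\label{descent-prop}
\begin{enumerate}
\item[(a)] If a commutative algebra $B\in\cat K$ generates $\cat K$ as a thick ideal, then $\br$ satisfies descent along~$B$, as a functor to connective spectra.
\item[(b)] Let $\Spc(\cat K)=U_1\cup U_2$ with $U_i$ quasi-compact and open. Let $\cat K_1,\cat K_2,\cat K_{12}$ be the idempotent complete localizations of~$\cat K$ on $U_1$, $U_2$ and $U_1\cap U_2$. Then the Mayer--Vietoris sequence of Picard groups continues as
$$
\cdots\to\Pic(\cat K_{12})\to\Br(\cat K)\to\Br(\cat K_1)\oplus\Br(\cat K_2)\to\Br(\cat K_{12})\,.
$$
\end{enumerate}
\end{Prop}

\begin{proof}
Presentable modules over $\Ind\cat K$ descend along any commutative algebra whose thick ideal contains the unit~\cite[Prop.\,3.45]{mat16}. This applies to~$B$, and to the product of the idempotent algebras of $U_1$ and~$U_2$. An invertible presentable module comes from $\br(\cat K)$ as soon as it is compactly generated, since its inverse is its dual. So it suffices to show that compact generation descends.

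In~(a), forgetting a $B$-module structure preserves compact objects, and the image generates. In~(b) we argue as in~\cite{toen}. If $M$ is compact over~$U_1$, the restriction of $M\oplus\Sigma M$ to $U_1\cap U_2$ extends to a compact object over~$U_2$, by the Thomason--Neeman theorem. The two glue to a global compact object. The same holds with $U_1$ and $U_2$ exchanged, so global compact objects generate over each~$U_i$, hence globally. Thus $\br(\cat K)$ is the connective cover of $\br(\cat K_1)\times_{\br(\cat K_{12})}\br(\cat K_2)$.
\end{proof}

\begin{Not}
\label{holim-not}
For a conjugation invariant set $\calF$ of subgroups, $\holim_\calF$ is the limit in spectra of a presheaf on the category of orbits $G/H$ with $H\in\calF$. If the presheaf is only defined on nontrivial subgroups, we omit $H=1$. If $N$ is normal and $\calF$ is stable under $H\mapsto HN$, then the limit can be computed on those $H\in\calF$ which contain~$N$, because $G/H\mapsto G/HN$ is left adjoint to the inclusion.
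\end{Not}

\begin{Cons}
\label{brc-cons}
Let $\Br_0(G)\subset\Br(G)$ consist of the classes which vanish on all elementary abelian $p$-subgroups~$E$. The algebra $\prod_Ek^{G/E}$ has full support, so Proposition~\ref{descent-prop}\,(a) applies to it. Writing $\pic(E)$ for $\pic(\stmod(kE))$, we obtain $\Br_0(G)=\pi_{-1}\holim_{\Orb(G)}\pic(E)$. Define
$$
\Brc(G)=\pi_{-1}\holim_{\Orb(G)}\tau_{\leq1}\pic(E)
\qquad\text{and}\qquad
U(G)=\holim_{\Orb(G)}\tau_{\geq1}\gl(k^{tE})\,.
$$
The homotopy groups of $\tau_{\leq1}\pic(E)$ are $T(E)$ and~$k^\times$, which gives~\eqref{brc-eq}. Since $\tau_{\geq2}\pic=\Sigma\tau_{\geq1}\gl$, we also have an exact sequence
\begin{equation}
\label{main-eq}
\pi_0\holim_{\Orb(G)}\tau_{\leq1}\pic\overset{\delta}\longrightarrow\pi_{-2}U(G)\to\Br_0(G)\to\Brc(G)\to\pi_{-3}U(G)\,.
\end{equation}
By~\cite{dade}, $T(E)$ is generated by~$\Omega k$. It is $\bbZ$ in rank at least two. In rank one, it is $\bbZ/2$ for $p$ odd and zero for $p=2$.
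\end{Cons}

\begin{Rem}
\label{orbit-rem}
We need the following facts, for which we refer to~\cite{gro}. With coefficients in a $\bbZ[1/p]$-module~$M$, the cohomology of $\Orb(G)$ is the equivariant cohomology of the poset of nontrivial elementary abelian $p$-subgroups. For $i>0$, the group $H^i(\Orb(G),k^\times)$ is finite of order prime to~$p$, and $H^i(\Orb(G),M)=0$ if $G$ is a $p$-group. If $S$ is a Sylow $p$-subgroup, then $H^1(\Orb(G),M)\to H^1(N_G(S),M)$ is injective.
\end{Rem}

\begin{Lem}
\label{brc-lem}
The group $\Brc(G)$ is finitely generated of rank~$b(G)$ and has no $p$-torsion. It is torsion-free if $G$ is a $p$-group. If $p$ is odd and all maximal elementary abelian $p$-subgroups have rank at least three, its torsion subgroup is $H^2(\Orb(G),k^\times)$.
\end{Lem}

\begin{proof}
Let $\Orb_{\geq2}\subset\Orb(G)$ be the full subcategory given by $\calA_{\geq2}(G)$. Let $\bbZ_{\geq2}$ be the presheaf equal to~$\bbZ$ there and to zero in rank one. Then $\lim^1\bbZ_{\geq2}=H^1(\Orb_{\geq2},\bbZ)$ is free of rank~$b(G)$. For $p=2$ we have $T=\bbZ_{\geq2}$. For $p$ odd, multiplication by~$2$ gives an extension $\bbZ_{\geq2}\to T\to\bbZ/2$. Since $\Omega k$ maps to the generator of $\lim^0\bbZ/2$, the sequence
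$$
0\to H^1(\Orb_{\geq2},\bbZ)\to{\lim}^1\,T\to H^1(\Orb(G),\bbZ/2)
$$
is exact. The first two assertions follow from~\eqref{brc-eq} and Remark~\ref{orbit-rem}.

Under the last hypothesis, the elementary abelian subgroups of~$S$ of rank at least three lie in a single component of $\calA_{\geq2}(S)$, see~\cite[\S2]{bouc}. So $\Orb_{\geq2}$ is connected, $\lim^0T$ is generated by~$\Omega k$, and the first map of~\eqref{brc-eq} is zero. That component is stable under $N_G(S)$, so $H^1(\Orb(G),\bbZ/2)$ injects into $H^1(\Orb_{\geq2},\bbZ/2)$ by Remark~\ref{orbit-rem}. A torsion element of $\lim^1T$ restricts to zero in $H^1(\Orb_{\geq2},\bbZ)$. Hence it maps to zero in $H^1(\Orb(G),\bbZ/2)$, and so it is zero.
\end{proof}

\section{Units of filtered algebras}
\label{units-sect}

In this section and in Sections~\ref{defect-sect} and~\ref{extra-sect}, an \emph{algebra} is a nonunital $\mathbb{E}_\infty$-algebra over~$k$. Every module is a \emph{trivial} algebra, with zero multiplication.

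\begin{Def}
\label{U-def}
For an algebra~$A$, let $\bbU(A)$ be the fiber of $\gl(k\oplus A)\to\gl(k)$. We shall use three standard properties.
\begin{enumerate}
\item If $\pi_0A$ consists of nilpotent elements, then $\Omega^\infty\bbU(A)\simeq\Omega^\infty A$ naturally, as pointed spaces. The group law on~$\pi_0$ is $x+y+xy$.
\item On trivial algebras, $\bbU(A)\simeq\tau_{\geq0}A$ naturally, as spectra.
\item Let $n\geq1$. The trivial algebra functor identifies modules concentrated in degrees $[n,2n]$ with those algebras concentrated in these degrees whose product $\pi_n\otimes\pi_n\to\pi_{2n}$ is zero. Indeed, in this range the free algebra on~$M$ is $M\oplus\tau_{\leq2n}\Sym^2M$.
\end{enumerate}
\end{Def}

We need negative homotopy groups for~$\bbU$. A \emph{filtered algebra} $A$ is an algebra in the category of towers $F^1\leftarrow F^2\leftarrow\cdots$, for the Day convolution. Each $A^{[a,b)}=F^a/F^b$ is an algebra, and $\gr^mA=A^{[m,m+1)}$ is naturally trivial. We call $m$ the \emph{weight}.

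\begin{Prop}
\label{hat-prop}
There are functors $\hU^{[a,b)}$ from filtered algebras to spectra, with compatible natural maps $\bbU(A^{[a,b)})\to\hU^{[a,b)}(A)$, such that\,:
\begin{enumerate}
\item[(a)] There are fiber sequences $\hU^{[b,c)}\to\hU^{[a,c)}\to\hU^{[a,b)}$, and $\hU^{[m,m+1)}=\gr^m$.
\item[(b)] The functors $\hU^{[a,b)}$ preserve limits. They agree with $\bbU(A^{[a,b)})$ if $\gr A$ is connective, and with $A^{[a,b)}$ on trivial filtered algebras.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\hU^{[a,b)}$ be the $n$-excisive approximation $P_n$ of $A\mapsto\bbU(A^{[a,b)})$, for $n\geq b$, see~\cite[\S6.1.1]{ha}. Let $QA$ be the graded module of derived indecomposables of $\gr A$. The functor $Q$ preserves colimits. The adic filtration of $\gr^mA$ is finite, and its quotients are the weight~$m$ parts of $\Sym^j(QA)$ for $j\leq m$, see~\cite{bm}. Hence $\gr^m$ is $m$-excisive, and $\gr A$ is connective if $QA$ is.

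The value of $P_nF$ at~$A$ is computed from the values of~$F$ at arbitrarily long iterated joins of~$A$ with nonempty finite sets. Each join replaces $QA$ by a sum of copies of $\Sigma QA$, and $QA$ is bounded below if $A$ is compact. So, among functors preserving filtered colimits, $P_n$ inverts every transformation which is an equivalence whenever $\gr A$ is connective. This applies to $\tau_{\geq0}\gr^m\to\gr^m$, and to the map from $\bbU(A^{[b,c)})$ to the fiber of $\bbU(A^{[a,c)})\to\bbU(A^{[a,b)})$. We get~(a), and the independence of~$n$.

The first two assertions of~(b) follow from~(a). On trivial algebras, the two functors in question preserve colimits of filtered modules and agree on connective ones, so they agree.
\end{proof}

We write $\partial$ and $\hat\partial$ for the boundary maps from $\pi_iA^{[1,m)}$ and $\pi_i\hU^{[1,m)}(A)$ to $\pi_{i-1}\gr^mA$. The image of $y\in\pi_iA^{[1,m)}$ in $\pi_i\gr^1A$ is denoted~$\bar y$.

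Let $p$ be odd. By the homology of symmetric groups with sign coefficients, $\Sym^j(\Sigma^{-1}k)=0$ for $1<j<p$, and the lowest homotopy group of $\Sym^p(\Sigma^{-1}k)$ is $\pi_{-2}=k$. A generator defines the Dyer--Lashof operation $q:\pi_{-1}\gr^1A\to\pi_{-2}\gr^pA$. If $A$ is linear over a commutative ring spectrum~$L$ and $h\in\pi_0L$, then
\begin{equation}
\label{cartan-eq}
q(hx)=h^p\,q(x)\,,
\end{equation}
because the Cartan formula for the lowest operation has only one term.

\begin{Lem}
\label{lambda-lem}
Suppose that $i=0$ and $m\geq2$, or that $p$ is odd, $i=-1$ and $2\leq m\leq p$. There are natural maps of pointed sets
$$
\lambda:\pi_iA^{[1,m)}\to\pi_i\hU^{[1,m)}(A)\,,
$$
compatible as $m$ varies, with $\lambda(y+z)=\lambda(y)+z$ for $z\in\pi_i\gr^{m-1}A$. We have $\hat\partial\lambda(y)=\partial y$, except for $(i,m)=(-1,p)$. In that case $\hat\partial\lambda(y)=\partial y+\zeta\,q(\bar y)$ for a universal constant $\zeta\in k$.
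\end{Lem}

\begin{proof}
The functor $\pi_iA^{[1,m)}$ is corepresented by the free algebra on a filtered module~$C$ whose only nonzero graded pieces are $\gr^1=\Sigma^ik$ and $\gr^m=\Sigma^{i-1}k$. This free algebra maps to the trivial algebra on~$C$, for which $\hat\partial=\partial$.

For $i=0$, define $\lambda$ by Definition~\ref{U-def}\,(1). The rule for $\lambda(y+z)$ holds because $yz$ has weight~$m$. The map from the free to the trivial algebra is bijective on $\pi_{-1}\gr^m$, which gives the boundary formula.

For $i=-1$, that map is an equivalence in weights~$<m$. This defines $\lambda$ on the universal class, hence everywhere. The same remains true after adding a free generator $z$ of weight $m-1$, which gives the rule for $\lambda(y+z)$. On $\pi_{-2}\gr^m$, the map is bijective if $m<p$, and its kernel is spanned by $q(\bar y)$ if $m=p$. The boundary formulas follow.
\end{proof}

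\begin{Cor}
\label{loop-cor}
Let $\varphi:\Omega^dA'\to A$ be a map of filtered algebras. Suppose that, modulo~$F^{N+1}$, it has a section~$\sigma$ as a map of filtered modules. Then
$$
\psi=\varphi\lambda\sigma:\ \pi_{i-d}A^{[1,m)}\to\pi_{i-d}\hU^{[1,m)}(A)
$$
is surjective for all $(i,m)$ as in Lemma~\ref{lambda-lem} with $m\leq N+1$. In particular, if $A^{[1,N+1)}\simeq0$, then $\pi_j\hU^{[1,N+1)}(A)=0$ for all $j\geq-d$.
\end{Cor}

\begin{proof}
The composite makes sense because $\hU$ commutes with~$\Omega$. For $m=2$ it is the identity. To pass from $m$ to $m+1$, take $\xi\in\pi_{i-d}\hU^{[1,m+1)}(A)$ and write its truncation as~$\psi(y)$. The pair $(i,m)$ is not the exceptional one, so $\partial y=\varphi\partial\sigma y=\hat\partial\psi(y)=0$. Choose a lift $\tilde y$ of~$y$. Then $\xi=\psi(\tilde y)+z=\psi(\tilde y+z)$ for some $z\in\pi_{i-d}\gr^mA$. For the last assertion, apply the case $i=0$ to $\Omega^e\varphi$ for every $e\geq0$.
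\end{proof}

\section{Elementary abelian groups}
\label{elem-sect}

Recall that an Azumaya algebra in $\bbZ/2$-graded vector spaces over~$k$ is either of \emph{even type}, $\End(V)$, or of \emph{odd type}, $\End(V)\otimes k[\theta]$ with $\theta$ odd and $\theta^2=1$. The odd type occurs only for $p$ odd. Both are separable.

\begin{Lem}
\label{local-lem}
Let $O=k[[x_1,\ldots,x_n]]$, and let $A$ be an Azumaya algebra in perfect $\bbZ/2$-graded complexes over~$O$. Let $A_0$ be the homology of $A\otimes_Ok$. Then
$$
A\simeq\big(A_0\otimes_kO,\ [d,-]\big)
$$
for an odd element $d\in A_0\otimes_kO$ with $d^2=0$. In particular, $A$ is an endomorphism algebra if $A_0$ has even type, and in any case the generic fiber of~$A$ has the same type as~$A_0$.
\end{Lem}

\begin{proof}
Transfer the multiplication to a minimal complex. This gives an $O$-linear $A_\infty$-structure $(m_1,m_2,\ldots)$ on $A_0\otimes O$, with $m_1\equiv0$ modulo the maximal ideal~$\mm$. The algebra $A_0$ is Azumaya, so its Hochschild cohomology vanishes in positive degrees. We may thus assume that, modulo~$\mm$, the structure is just the product $\mu$ of~$A_0$.

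Suppose that $m_2-\mu,m_3,m_4,\ldots$ vanish modulo~$\mm^j$, with $j\geq1$. Modulo $\mm^{j+1}$, the $A_\infty$-relations say that they are Hochschild cocycles. So they are coboundaries of cochains of arity at least one with coefficients in~$\mm^j$. These cochains define an $A_\infty$-isomorphism, congruent to the identity modulo~$\mm^j$, which removes them modulo~$\mm^{j+1}$. In the limit, $A$ becomes the graded algebra $A_0\otimes O$ with a differential. The latter is an odd derivation, hence equal to $[d,-]$ for some~$d$, and $f=d^2$ is central, that is, $f\in O$.

The element $f$ is a boundary. For $p$ odd, $f=[d,d/2]$. For $A_0=\End(V)$, we have $f=[d,de]$, where $e$ projects onto the even part of~$V$. The generic fiber of~$A$ is not zero, so $f=0$. Hence $A$ is the endomorphism algebra of the dg module $(A_0\otimes O,d)$ over $A_0\otimes O$, and in the even case also of the complex $(V\otimes O,d)$. These are perfect and homotopically projective because $O$ is regular.
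\end{proof}

Let $S=k[t_1,\ldots,t_r]$ be the commutative dg algebra with zero differential and with $t_i$ in degree~$-2$. The localization of $\Mod(S)$ away from~$k$ is the category of quasi-coherent dg modules over the sheaf $\cat S=\bigoplus_{n\in\bbZ}\Sigma^{-2n}\calO(n)$ on $\bbP=\bbP^{r-1}_k$. Locally, these are $\bbZ/2$-graded complexes.

\begin{Prop}
\label{formal-prop}
If $r\geq2$, every Azumaya algebra~$A$ over~$\cat S$ is an endomorphism algebra.
\end{Prop}

\begin{proof}
Let $x\in\bbP$ be a closed point, and choose a line $\ell$ through~$x$. On the curve~$\ell$, homology modulo torsion is a symmetric monoidal functor on perfect modules. So it takes $A|_\ell$ to a graded Azumaya algebra in vector bundles. Suppose that the fiber of~$A$ at~$x$ has odd type. Then so has this algebra, by Lemma~\ref{local-lem} applied over~$\widehat\calO_{\ell,x}$. The part of degree~$-1$ of its ungraded center is then a line bundle on~$\ell$ with square~$\calO(1)$, which is impossible.

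By Lemma~\ref{local-lem}, $A$ is therefore an endomorphism algebra over $\widehat\calO_{\bbP,x}$. This ring is a filtered colimit of rings smooth over~$\bbP$, by Popescu's theorem. So $A$ is an endomorphism algebra over one of them, and hence over an \'etale neighborhood of~$x$.

The pairs $(N,\ A\simeq\End N)$ thus form a torsor under the \'etale sheaf of invertible $\cat S$-modules. The minimal complex of an invertible module has rank one. So the nonzero homotopy sheaves are $\pi_0=\bbZ/2$, $\pi_1=\mathbb{G}_m$ and $\pi_{2j+1}=\calO(-j)$ for $j\geq1$. The obstructions to a global section lie in
$$
H^1(\bbP,\bbZ/2),\qquad H^2(\bbP,\mathbb{G}_m)\qquad\text{and}\qquad H^{2j+2}(\bbP,\calO(-j))\,.
$$
All these groups vanish\,: the last one could be nonzero only for $2j+2=r-1$ and $j\geq r$. The Postnikov tower converges, since the higher homotopy sheaves are quasi-coherent.
\end{proof}

Let $\bbT$ be a compact torus of rank~$r$, and let $k^{t\bbT}$ be the localization of $k^{h\bbT}$ away from~$k$.

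\begin{Cor}
\label{torus-cor}
If $r\geq2$ then $\Br(k^{t\bbT})=0$. If $r=1$ and $p$ is odd, then $\Br(k^{t\bbT})=\bbZ/2$, generated by an algebra with underlying module $1\oplus\Sigma^{-1}1$.
\end{Cor}

\begin{proof}
The corresponding statements over~$\cat S$ follow from Proposition~\ref{formal-prop}, and from Lemma~\ref{local-lem} with $O=k$. By Franz~\cite{franz}, $k^{h\bbT}$ and $S$ are equivalent as homotopy Gerstenhaber algebras, that is, as $\mathbb{E}_2$-algebras. So $\Mod(k^{t\bbT})\simeq\Mod(\cat S)$ as monoidal categories, though possibly not as symmetric ones. Algebras, bimodules and Morita equivalences depend only on the monoidal structure. It remains to see that the same is true here of the Azumaya condition.

We may check this after inverting one~$t_i$. Let $A$ be an algebra which is a compact generator as a module. The unit $\pi_*1\to\pi_*A$ is injective, because $\pi_*1$ is a domain. By Morita theory, $A$ is Azumaya if and only if it is a compact generator of the category of $A$-bimodules and the map $\pi_*1\to\pi_*\End_{A\text{-}A}(A)$ is bijective. Only this last map uses the symmetry, and its composite with $\pi_*\End_{A\text{-}A}(A)\to\pi_*A$ is the unit. So it is bijective if and only if the latter map is injective with image~$\pi_*1$. This condition does not involve the symmetry.
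\end{proof}

\begin{Thm}[Dade's theorem for Azumaya algebras]
\label{dade-thm}
Let $E$ be elementary abelian of rank~$r$. If $r\geq2$ then $\Br(E)=0$. If $r=1$ and $p$ is odd, then $\bbZ/2=\Br(k^{tS^1})\to\Br(E)$ is bijective.
\end{Thm}

\begin{proof}
Embed $E$ as the $p$-torsion of~$\bbT$ and put $\Theta=\bbT/E$. By~\cite[\S3]{mat15}, $k^{t\bbT}\to k^{tE}$ is a faithful $\Theta$-Galois extension, $\Mod(k^{t\bbT})\simeq\Mod(k^{tE})^{h\Theta}$, and $\Theta$ acts through a homomorphism $\Theta\to BE$. Let $\cat C$ be an invertible module over $\cat K=\stmod(kE)$. We show that it comes from~$k^{t\bbT}$.

\smallbreak
\textit{Claim}\,: The class of~$\cat C$ lifts to $\pi_0\br(\cat K)^{h\Theta}$.

Put $I=\tau_{\geq1}k^{tE}$. The obstructions lie in $H^2(B\Theta,T(E))$, in $H^3(B\Theta,k^\times)=0$ and in $\pi_{-3}\bbU(I)^{h\Theta}$. The first obstruction is pulled back from $H^2(B^2E,T(E))=\Hom(E,T(E))=0$. We check that $\bbU(I)^{h\Theta}$ is connective. A generator of $\pi_1I=k$ has square zero. This is clear for $p$ odd. For $r\geq2$, the generator is a transfer from a maximal subgroup, to which it restricts trivially. By Definition~\ref{U-def}, each $\tau_{[n,n+1]}I$ is thus a trivial algebra, and the homotopy fixed point spectral sequences of $\bbU(I)$ and of~$I$ have the same~$d_2$. It is the Koszul differential of $\pi_*I=H_{*-1}(BE)$, which is a free module over the exterior algebra~$H_*(\Theta)$. So the $E_3$-page is concentrated in filtration zero. Hence the Claim.

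\smallbreak
Thus $\cat C$ extends to a local system of modules over~$B\Theta$. Each $\gamma\in\pi_1\Theta$ acts as an automorphism of the identity functor of~$\cat C$. For $Y\in\cat K$ and $M\in\cat C$, we have $\gamma_{Y\otimes M}=\gamma_Y\otimes\gamma_M$ and $\gamma_Y^p=1$. The morphism groups of~$\cat C$ are finite dimensional, so $\cat C$ splits as a $\cat K$-module according to generalized eigenvalues. The $\cat K$-linear endomorphisms of the identity of~$\cat C$ form the field $\hat H^0(E,k)=k$, so a single character $\chi:\pi_1\Theta\to k^\times$ occurs. Twisting the local system by $\chi^{-1}\in H^2(B\Theta,k^\times)$, we may assume that every $\gamma$ is unipotent.

Let $M$ be a generator of~$\cat C$. Its left Kan extension along $*\to B\Theta$ is an equivariant object. The underlying object $M'$ is the iterated cone on~$M$ of the nilpotent maps $\gamma_i-1$, for a basis $\gamma_1,\ldots,\gamma_r$ of~$\pi_1\Theta$. So $M'$ is again a generator, and $\End(M')$ is a $\Theta$-equivariant Azumaya algebra. It descends to~$k^{t\bbT}$, where it is Azumaya by faithfulness.

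By Corollary~\ref{torus-cor}, it remains to see that $k\oplus\Omega k$ is not of the form $N\otimes N^*$ when $r=1$ and $p$ is odd. Each nonprojective indecomposable summand of~$N$ contributes a summand~$k$, and $\Omega k\not\simeq k$. So $N$ would be indecomposable, of dimension prime to~$p$. But $k\oplus\Omega k$ has dimension~$p$.
\end{proof}

\begin{Cor}
\label{br0-cor}
If $G$ has rank at least two, then $\Br(G)=\Br_0(G)$.
\end{Cor}

\begin{proof}
Every subgroup of order~$p$ lies in an elementary abelian subgroup of rank two.
\end{proof}

\section{Descent for units}
\label{defect-sect}

\begin{Def}
For a $p$-group $P\neq1$, consider the algebra $I(P)=\tau_{\geq1}k^{tP}$. Its underlying module is $\Sigma k_{hP}$, and $\bbU I(P)=\tau_{\geq1}\gl(k^{tP})$. The \emph{defect} $D(P)$ is the cofiber of
$$
\bbU I(P)\longrightarrow U(P)=\holim_{\Orb(P)}\bbU I(E)\,.
$$
It is a presheaf on orbit categories of nontrivial $p$-subgroups, and it vanishes on elementary abelian groups.
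\end{Def}

\begin{Not}
\label{R-not}
Let $V$ be a $p$-group, $R=k^{hV}$ and $\Gamma=\fib(R\to k^{tV})$. If $V$ acts on an algebra~$J$ and $W\leq V$, the norm identifies $J_{hW}$ with $\Gamma\otimes_RJ^{hW}$. This makes $J_{hW}$ an algebra, naturally in the orbit~$V/W$.

Let $\calF$ be a family of subgroups of~$V$. Its \emph{support} is the union of the supports of the modules $k(V/W)$, $W\in\calF$, in $\Spec H^*(V,k)$. Thick subcategories of $\mathrm{D}^b(kV)$ are determined by their supports~\cite{bcr,ci}. Hence, by~\cite{mnn}, for every $R$-module~$Y$,
\begin{equation}
\label{compl-eq}
\holim_{W\in\calF}\,Y\otimes_Rk^{hW}\ \text{ is the completion of $Y$ along the support of~$\calF$.}
\end{equation}
By Quillen's theorem, the family of elementary abelian subgroups has full support.
\end{Not}

\begin{Lem}
\label{orbits-lem}
Let $Z\neq1$ be normal in~$P$. For $Z\leq H\leq P$, there is a natural equivalence of algebras $I(Z)_{h(H/Z)}\simeq I(H)$.
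\end{Lem}

\begin{proof}
Take $V=P/Z$ and $W=H/Z$. The map $k^{tH}\to(k^{tZ})^{hW}$ becomes an equivalence after applying $\Gamma\otimes_R-$, since the norm $(k_{hZ})_{hW}\to(k_{hZ})^{hW}$ does. We obtain maps of algebras
$$
I(Z)_{hW}\to\Gamma\otimes_R(k^{tZ})^{hW}\simeq\Gamma\otimes_Rk^{tH}\to k^{tH}\,.
$$
The composite with $k^{tH}\to\Sigma k_{hH}$ is an equivalence, because $I(Z)\to\Sigma k_{hZ}$ is one.
\end{proof}

\begin{Lem}
\label{block-lem}
Let $V$ act on an algebra~$J$ with finite dimensional homotopy groups, concentrated in positive degrees. Cut $J$ into blocks $\tau_{[n_i,n_{i+1})}J$, where $1=n_0<n_1<\cdots$. Call a block \emph{negligible} if it is equivariantly a trivial algebra and its support lies in that of~$\calF$. If all blocks but the first are negligible, then the cofiber of
$$
\bbU(J_{hV})\to\holim_{W\in\calF}\bbU(J_{hW})
$$
does not change when $J$ is replaced by its first block. If all blocks are negligible, this cofiber is zero.
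\end{Lem}

\begin{proof}
By connectivity, $\bbU(J_{hW})$ is the limit of a tower whose layers are $\bbU(M_{hW})$, where $M$ runs through the blocks. If $M$ is negligible, this layer is $M_{hV}\otimes_Rk^{hW}$. The $R$-module $M_{hV}=\Gamma\otimes_RM^{hV}$ is complete, since $M^{hV}$ is perfect with support in that of~$\calF$. Now apply~\eqref{compl-eq}.
\end{proof}

\begin{Prop}
\label{reduce-prop}
Let $Z$ be a central subgroup of order~$p$ of the $p$-group~$P$. Write $\Phi$ for the Frattini subgroup.
\begin{enumerate}
\item[(a)] We have $\pi_iD(P)=0$ for $i\geq0$, and $\pi_iD(P)=\pi_iU(P)$ for $i<0$.
\item[(b)] We have $D(P)\simeq\holim D(H)$, over the subgroups $H$ with $\Phi(H)\leq Z$.
\item[(c)] Each group $\pi_iD(P)$ is killed by a power of~$p$.
\item[(d)] If the center of~$P$ is not cyclic, then $D(P)=0$.
\item[(e)] If $p$ is odd, then $D(P)\simeq\holim_{\calE}D(H)$, where $\calE$ consists of the subgroups $H$ of exponent~$p$ with $[H,H]\leq Z$.
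\end{enumerate}
\end{Prop}

\begin{proof}
(a) By Notation~\ref{holim-not} with $N=Z$ and by~\eqref{compl-eq}, we have $I(P)\simeq\holim_{\Orb(P)}I(E)$. Applying $\Omega^\infty$ shows that $\bbU I(P)$ is the connective cover of~$U(P)$.

(b) The presheaf~$U$ is a right Kan extension from~$\Orb(P)$. So it satisfies descent for every family containing the elementary abelian subgroups, and it suffices to prove the statement for~$\bbU I$. We may restrict to $H\geq Z$. Apply Lemmas~\ref{orbits-lem} and~\ref{block-lem} with $V=P/Z$, $J=I(Z)$, blocks of length one, and $\calF$ the family of elementary abelian subgroups of~$V$.

(c) By (a) and~(b), we may assume that $V=P/Z$ is elementary abelian. Induce a faithful complex character from $Z$ to~$P$, and let $S$ be the unit sphere of this representation, which has complex dimension $w=|V|$. Multiplication by the Euler class shows that each block $\tau_{[2wi+1,\,2w(i+1)]}I(Z)$ is a shift of $C_*(S/Z)$ in $\mathrm{D}^b(kV)$. The group $Z$ acts freely on~$S$. So the stabilizer in~$P$ of a point of $S/Z$ has the form $Z\times K$, where $K$ embeds in~$V$, and it is elementary abelian. Thus all blocks but the first are negligible for the family of images of elementary abelian subgroups. By Lemma~\ref{block-lem}, $D(P)$ is a finite extension of $k$-modules.

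(d) Let $Z'\neq Z$ be another central subgroup of order~$p$. In~(b) we may restrict to $H\geq ZZ'$. Apply~(b) again to $H$ and~$Z'$. The subgroups which occur have Frattini subgroup in $Z\cap Z'=1$, so $D(H)=0$.

(e) By~(b) and the transitivity of Kan extensions, we may again assume that $V=P/Z$ is elementary abelian. The extension class is $e=\omega+\beta\kappa$, where $\omega\in\Lambda^2V^*$ is nilpotent and $\kappa\in V^*$ is the $p$-th power map. Each block $\tau_{[2m-1,2m]}I(Z)$ is a trivial algebra by Definition~\ref{U-def}\,(3), and it is a shift of the cone of~$e$. So it is negligible for the family of subgroups of~$\ker\kappa$, and we conclude as in~(b).
\end{proof}

\section{Extraspecial groups}
\label{extra-sect}

In this section $p$ is odd, and $H$ is a group of exponent~$p$ such that $Z=[H,H]$ has order~$p$. Let $r$ be the dimension of $V=H/Z$, and $2n$ the rank of the commutator form~$\omega$. The elementary abelian subgroups containing~$Z$ correspond to the family $\calF$ of isotropic subspaces of~$V$. The rank of~$H$ is $r-n+1$. We keep Notation~\ref{R-not}, so that $\pi_*R=S\otimes\Lambda(\epsilon_1,\ldots,\epsilon_r)$ with $S=k[t_1,\ldots,t_r]$.

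We first replace $Z$ by a circle. Put $\tilde H=H\times_ZS^1$ and $\Theta=S^1/Z$. The group $\tilde H/Z=V\times\Theta$ acts on~$k^{tZ}$. Hence $V$ acts on $k^{tS^1}=(k^{tZ})^{h\Theta}$, whose homotopy is $k[t^{\pm1}]$ with $t$ in degree~$-2$, and on the algebra $J=\tau_{\geq1}k^{tS^1}$.

\begin{Lem}
\label{circle-lem}
The cofiber $D'$ of $\bbU(J_{hV})\to\holim_{\calF}\bbU(J_{hW})$ is $D(H)^{h\Theta}$. Consequently, if $\pi_iD'=0$ for $i>j$, then $\pi_iD(H)=0$ for $i>j$ and $\pi_jD(H)\simeq\pi_jD'$.
\end{Lem}

\begin{proof}
By Lemma~\ref{orbits-lem}, we must show that $\bbU(J_{hW})\to\bbU(I(Z)_{hW})^{h\Theta}$ is an equivalence. The block $M=\tau_{[2m-1,2m]}I(Z)$ is a trivial algebra. As a module, it is a shift of the cone of $c\pm\omega\in H^2(BV\times B\Theta)$, where $c$ generates $H^2(B\Theta)$. So $M^{h\Theta}=\tau_{[2m,2m]}J$, and it suffices to show that $(M^{h\Theta})_{hW}\to(M_{hW})^{h\Theta}$ is an equivalence. Since $\omega$ is nilpotent, $c$ acts nilpotently on~$M$. Thus $M$ lies in the thick subcategory generated by~$M/c$. The latter is coinduced from~$V$, and for coinduced modules the statement is clear. The consequence holds because $D(H)$ is bounded above and $\Theta$ is connected.
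\end{proof}

For an $R$-module~$Y$, let $\calJ(Y)$ be the filtered module with $F^m=(\tau_{\geq2m}J)^{hV}\otimes_RY$. Thus $\pi_*\gr^m\calJ(Y)=t^{-m}\pi_*Y$. If $Y$ is an algebra over~$R$, then $\calJ(Y)$ is a filtered algebra. For $b\geq0$, consider the following elements of~$\pi_*R$\,:
$$
y_b=\sum_{i,j}\omega_{ij}\,t_i^{p^b}\epsilon_j
\qquad\text{and}\qquad
z_b=\sum_{i,j}\omega_{ij}\,t_i^{p^{b+1}}t_j\,.
$$
Up to units, $y_0=\beta\omega$, $y_{b+1}=\mathcal{P}^{p^b}y_b$ and $z_b=\beta y_{b+1}$.

\begin{Lem}
\label{geom-lem}
The sequence $z_0,\ldots,z_{n-1}$ is regular in~$S$, and its zero locus is the support of~$\calF$. At a point $x\in V\otimes k$ where $z_0=\cdots=z_{a-1}=0$ and $z_a\neq0$, the forms $y_0,\ldots,y_a$ are linearly independent.
\end{Lem}

\begin{proof}
Let $F$ be the Frobenius of $V\otimes k$. At~$x$ we have $y_b=\omega(F^bx,-)$ and $z_b=\omega(F^{b+1}x,x)$. If $z_0,\ldots,z_{a-1}$ vanish at~$x$, then $x,Fx,\ldots,F^ax$ and the radical of~$\omega$ span an isotropic subspace. If these vectors are dependent modulo the radical, this subspace is $F$-stable, hence defined over~$\bbF_p$, and all $z_b$ vanish at~$x$. This gives the second assertion. For $a=n$ the dependence is automatic. So the zero locus is the union of the $W\otimes k$ for $W\in\calF$, which has codimension~$n$.
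\end{proof}

\begin{Def}
For an $R$-module~$Y$, put $M_b=\pi_*Y/(y_0,z_0,\ldots,y_{b-1},z_{b-1})$. We say that $Y$ is \emph{$a$-regular} if the following holds for every $b\leq a$\,: the kernel of~$y_b$ on~$M_b$ is $y_bM_b$, and $z_b$ acts injectively on $M_b/y_b$, bijectively for $b=a$.
\end{Def}

\begin{Lem}
\label{kudo-lem}
Let $Y$ be $a$-regular.
\begin{enumerate}
\item[(a)] If $N<N'$ are multiples of $p^{a+1}$, then $\calJ(Y)^{[N+1,N'+1)}\simeq0$.
\item[(b)] If an $R$-linear map $Y'\to Y$ is onto on homotopy, then $\calJ(Y')\to\calJ(Y)$ has a section modulo~$F^{N+1}$, as a map of filtered $k$-modules, for every~$N$.
\end{enumerate}
\end{Lem}

\begin{proof}
Extend the filtration to all $m\in\bbZ$, using $k^{tS^1}$ in place of~$J$. Its spectral sequence starts with $E_1(Y)=\pi_*Y[t^{\pm1}]$, and $d_j$ raises weight by~$j$. It is a module over $E_*(R)$, and $\pi_*Y$ consists of permanent cycles. The Serre spectral sequence of $B\tilde H\to BV$ maps to~$E_*(R)$. So Kudo's transgression theorem~\cite{kudo} gives, up to units,
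\begin{equation}
\label{kudo-eq}
d_{p^b}(t^{p^b})=y_b
\qquad\text{and}\qquad
d_{(p-1)p^b}\big(y_b\,t^{(p-1)p^b}\big)=z_b\,.
\end{equation}
Suppose that $E_{p^b}(Y)=M_b[t^{\pm p^b}]$, with $b\leq a$. The next page is
$$
\big(M_b/y_b\ \oplus\ y_bM_b\cdot t^{(p-1)p^b}\big)[t^{\pm p^{b+1}}]\,.
$$
For weight reasons, the next differential is the second one in~\eqref{kudo-eq}. It is injective on the second summand, and it leaves $M_{b+1}[t^{\pm p^{b+1}}]=E_{p^{b+1}}(Y)$. Finally $M_{a+1}=0$. All these differentials preserve the intervals of weights $[ip^{a+1}+1,(i+1)p^{a+1}]$, which proves~(a).

The computation also shows that each $E_j(Y)$ is generated by $\pi_*Y$ over~$E_j(R)$. So, in~(b), the map is onto on every page. It is then onto on the groups of boundaries, hence on the groups of cycles, hence on every $\pi_*(F^m/F^{m'})$. A tower of length~$N$ is an object of the derived category of a quiver of type~$A_N$. It is therefore a direct sum of shifted interval objects, and these corepresent the functors $\pi_*(F^m/F^{m'})$. We construct the section on each summand.
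\end{proof}

\begin{Cons}
\label{strata-cons}
Filter the complement of the support of~$\calF$ by the strata
$$
\{z_0=\cdots=z_{a-1}=0,\ z_a\neq0\}\qquad\text{for }0\leq a<n\,.
$$
To the $a$-th stratum we attach the algebra
$$
B_a=\fib\big(\Gamma^\wedge_{(z_0,\ldots,z_{a-1})}\to\Gamma^\wedge_{(z_0,\ldots,z_a)}\big)\,.
$$
We now map a highly looped algebra onto it. Extend $z_0,\ldots,z_a$ to a homogeneous system of parameters of~$S$ by adding $f_1,\ldots,f_d$, where $d=r-a-1$. For $g\in S$, put $\Gamma_g=\fib(R\to R[g^{-1}])$. Then $\Gamma$ is the tensor product of the $\Gamma_g$ over all the parameters. Put $\Gamma_f=\bigotimes_i\Gamma_{f_i}$ and
$$
\Psi(Y)=\big(Y^\wedge_{z_a}[z_a^{-1}]\big)^\wedge_{(z_0,\ldots,z_{a-1})}\,.
$$
Tensoring with $\Gamma_g$ does not change the $g$-completion, and the fiber of $\Gamma_g\otimes Y\to Y^\wedge_g$ is $\Omega(Y^\wedge_g[g^{-1}])$. So $B_a\simeq\Omega\Psi(\Gamma_f)$ as algebras. The maps of algebras $\Omega R[f_i^{-1}]\to\Gamma_{f_i}$ therefore induce a map of algebras over~$R$
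$$
\varphi:\Omega^{r-a}L_a\to B_a\,,\qquad\text{where }L_a=\Psi\big(R[(f_1\cdots f_d)^{-1}]\big)\,.
$$
\end{Cons}

\begin{Lem}
\label{strata-lem}
The map $\varphi$ is onto on homotopy, and both $L_a$ and $B_a$ are $a$-regular.
\end{Lem}

\begin{proof}
The ring $\pi_*R$ is free over the polynomial ring on the parameters. So $\pi_*R[(f_1\cdots f_d)^{-1}]\to\pi_{*-d}\Gamma_f$ is a split surjection of free $k[z_0,\ldots,z_a]$-modules. On such modules, $\Psi$ is computed by the ordinary graded completions. This gives surjectivity.

It also shows that $\pi_*L_a$ and $\pi_*B_a$ have the form $N\otimes\Lambda(\epsilon_1,\ldots,\epsilon_r)$, where $N$ is a module over $\hat S=S[z_a^{-1}]^\wedge_{(z_0,\ldots,z_{a-1})}$ on which $z_0,\ldots,z_{a-1}$ is a regular sequence. By Lemma~\ref{geom-lem}, the maximal minors of the matrix of $y_0,\ldots,y_a$ generate the unit ideal of~$\hat S$. So these forms are a basis of a direct summand of $\bigoplus_j\hat S\epsilon_j$, with a projective complement~$C$. Our modules are then $\Lambda(y_0,\ldots,y_a)\otimes_{\hat S}\Lambda(C)\otimes_{\hat S}N$, and regularity follows.
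\end{proof}

\begin{Thm}[Vanishing below the rank]
\label{vanish-thm}
We have $\pi_{-j}D(H)=0$ for $j\leq r-n$.
\end{Thm}

\begin{proof}
Let $N$ be a multiple of~$p^n$, and write $\hU_N(Y)=\hU^{[1,N+1)}(\calJ(Y))$. This functor preserves limits of algebras over~$R$, because its layers do. Since $\Gamma\otimes_Rk^{hW}=k_{hW}$ is connective, Proposition~\ref{hat-prop} gives
$$
\bbU\big((\tau_{\leq2N}J)_{hW}\big)\simeq\hU_N(\Gamma\otimes_Rk^{hW})\,.
$$
By~\eqref{compl-eq} and Lemma~\ref{geom-lem}, the limit over $W\in\calF$ is $\hU_N(\Gamma^\wedge_{(z_0,\ldots,z_{n-1})})$. Hence $D'$ is the limit over~$N$ of spectra which have a finite filtration with quotients $\Sigma\hU_N(B_a)$, for $0\leq a<n$.

By Lemmas~\ref{strata-lem} and~\ref{kudo-lem}, Corollary~\ref{loop-cor} applies to $\Omega^{r-a}\calJ(L_a)\to\calJ(B_a)$. It gives $\pi_i\hU_N(B_a)=0$ for $i\geq a-r$. As $a\leq n-1$, we get $\pi_iD'=0$ for $i\geq n-r$. We conclude by Lemma~\ref{circle-lem}.
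\end{proof}

Only one group escapes this theorem in degree~$-2$.

\begin{Prop}
\label{heis-prop}
If $H$ has order~$p^3$, then $\pi_{-2}D(H)$ has at most $p^p$ elements.
\end{Prop}

\begin{proof}
Here $r=2$ and $n=1$. Cut $J$ into blocks of $p$ consecutive weights. The module $R[z_0^{-1}]$ is $0$-regular, so all blocks are supported on $z_0=0$ by Lemma~\ref{kudo-lem}\,(a). All but the first are trivial algebras. By Lemmas~\ref{block-lem} and~\ref{circle-lem} and the preceding proof,
$$
\pi_{-2}D(H)\simeq\pi_{-3}\hU^{[1,p+1)}(A)\,,\qquad\text{where }A=\calJ(B_0)\,.
$$
Apply Corollary~\ref{loop-cor} to $\varphi:\Omega^2\calJ(L_0)\to A$. As $A^{[1,p+1)}\simeq0$, the map $\partial:\pi_*A^{[1,p)}\to\pi_{*-1}\gr^pA$ is bijective. The case $i=0$ of Lemma~\ref{lambda-lem} then shows that $\hat\partial$ maps onto $\pi_{-3}\gr^pA$. So our group is the kernel of $\hat\partial$ on $\pi_{-3}\hU^{[1,p)}(A)$. By the case $i=-1$, it suffices to count the solutions $y\in\pi_{-3}A^{[1,p)}$ of
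\begin{equation}
\label{AS-eq}
\partial y+\zeta\,\varphi\,q(\sigma\bar y)=0\,.
\end{equation}
A solution is determined by~$\bar y$, because $\partial$ is injective.

The zeros of~$z_0$ are the $p+1$ rational points~$x$ of~$\bbP^1$. Let $K=\prod_xK_x$ be the product of the Laurent series fields at these points, and $C\subset K$ the ring of regular functions on the complement. The kernel of $\pi_*L_0\to\pi_{*-2}B_0$ is $\pi_*R[z_0^{-1}]$. After inverting~$z_0$, the class $\epsilon_1\epsilon_2$ is a multiple of~$y_0$. So, modulo~$y_0$ and in degree zero, $\varphi$ is the projection $K\to K/C$.

Let $y$ solve~\eqref{AS-eq}. The class $\sigma\bar y$ is a cycle for~$d_1$, so $\sigma\bar y=h\,y_0t^{-1}$ with $h\in K$, and $\bar y$ only depends on $h$ modulo~$C$. By~\eqref{kudo-eq}, we have $\partial\sigma y\equiv c\,h\,z_0t^{-p}$ modulo~$y_0$, for some $c\in k^\times$. By~\eqref{cartan-eq}, $q(\sigma\bar y)=h^p\,q(y_0t^{-1})$. The class $q(y_0t^{-1})$ is defined in $H^{2p+2}(V)\,t^{-p}$. It vanishes on every subgroup of order~$p$, since $y_0$ does. So its polynomial part is a scalar multiple of $z_0t^{-p}$. Thus~\eqref{AS-eq} implies
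$$
h+u\,h^p\in C
$$
for a fixed $u\in k$. By partial fractions, $K/C=\big(\prod_x\widehat\calO_x\big)/k$. The map $h\mapsto h+uh^p$ is onto on~$k$, and its kernel on each $\widehat\calO_x$ is its kernel on~$k$, which has order $1$ or~$p$. So its kernel on $K/C$ has at most $p^{p+1}/p$ elements.
\end{proof}

\section{Brauer groups of finite groups}
\label{main-sect}

\begin{Lem}
\label{global-lem}
For $i<0$ we have $\pi_iU(G)=\pi_i\holim_PD(P)$, where $P$ runs through the nontrivial $p$-subgroups of~$G$. This group is killed by a power of~$p$.
\end{Lem}

\begin{proof}
We have $U(G)=\holim_PU(P)$. The presheaves $\pi_j\bbU I=\hat H^{-j}(-,k)$ are Mackey functors over~$k$ which vanish on the trivial group. So their higher limits vanish~\cite[Prop.\,5.14]{jm}, and $\holim_P\bbU I(P)$ is connective. The last assertion follows from Proposition~\ref{reduce-prop}\,(a) and~(c).
\end{proof}

\begin{Thm}
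\label{allp-thm}
Let $p$ be any prime and let $G$ have rank at least two. The kernel and the cokernel of $\Br(G)\to\Brc(G)$ are killed by a power of~$p$. If $G$ is a $p$-group with noncyclic center, then $\Br(G)=0$.
\end{Thm}

\begin{proof}
Combine Corollary~\ref{br0-cor}, the sequence~\eqref{main-eq} and Lemma~\ref{global-lem}. In the second case, $\Br(G)=\Brc(G)\simeq\bbZ^{b(G)}$ by Proposition~\ref{reduce-prop}\,(d) and Lemma~\ref{brc-lem}. For $E_0$ central and elementary abelian of rank two, the inclusions $E\leq EE_0\geq E_0$ contract $\calA_{\geq2}(G)$ equivariantly, so $b(G)=0$.
\end{proof}

From now on $p$ is odd. For a $p$-group~$P$, the source of $\delta$ in~\eqref{main-eq} is $\lim^0T$, by Remark~\ref{orbit-rem}. Let $\LC(P,M)$ be the group of $P$-invariant functions $\calA_{\geq2}(P)\to M$ which are constant on connected components. Each $f\in\LC(P,\bbZ)$ defines an element $(\Omega^{2f(E)}k)_E$ of $\lim^0T$, trivial in rank one. We write $\delta(f)\in\pi_{-2}D(P)$ for its image.

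\begin{Prop}
\label{pi2-prop}
We have $\pi_{-1}D(P)=0$. The map $\delta$ induces a surjection $\LC(P,\bbZ/p)\to\pi_{-2}D(P)$, whose kernel consists of the constant functions.
\end{Prop}

\begin{proof}
Suppose first that $P$ is extraspecial of order~$p^3$ and exponent~$p$. Then $\calA_{\geq2}(P)$ consists of $p+1$ points. The image of restriction $T(P)\to\bbZ^{p+1}$ is generated by $(1,\ldots,1)$ and $2p\,\bbZ^{p+1}$, see~\cite{ct04} and also~\cite[\S4]{bouc}. This image is the kernel of $\delta$ on $\lim^0T$. So $\delta$ embeds $\LC(P,\bbZ/p)$ modulo constants, a group of order~$p^p$. We conclude by Theorem~\ref{vanish-thm} and Proposition~\ref{heis-prop}.

If $P$ is cyclic, then $D(P)=0$ by Proposition~\ref{reduce-prop}\,(e). Otherwise, choose a normal elementary abelian subgroup~$E_0$ of rank two, and a central subgroup $Z\leq E_0$ of order~$p$. Let $\calE$ be as in Proposition~\ref{reduce-prop}\,(e). It is stable under $H\mapsto HE_0$, because $[P,E_0]\leq Z$ and $p$ is odd. We use the letter $X$ for the nonabelian members of~$\calE$ of order~$p^3$. By Theorem~\ref{vanish-thm}, we have $\pi_{-1}D(P)=0$ and
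$$
\pi_{-2}D(P)=\lim_{H\in\calE}\pi_{-2}D(H)\,,
$$
and only the terms $H=X$ can be nonzero. So an element $\xi$ of this group is killed by~$p$ and is determined by its restrictions~$\xi|_X$. Moreover, $\xi|_X=0$ unless $X$ is maximal in~$\calE$, and maximal members contain~$E_0$.

\smallbreak
\noindent\textit{Surjectivity}\,: For $X\geq E_0$, write $\xi|_X=\delta(f_X)$ for the unique $f_X\in\LC(X,\bbZ/p)$ with $f_X(E_0)=0$. Let $E\geq Z$ be elementary abelian of rank two, not commuting with~$E_0$. Then $X=EE_0$ is the only such subgroup containing~$E$, and we put $f(E)=f_X(E)$. Put $f=0$ on the rest of $\calA_{\geq2}(P)$. If such an $E$ lies in a larger elementary abelian subgroup~$E'$, then $X$ is properly contained in $E'E_0\in\calE$, so $f(E)=0$. Thus $f$ is supported on isolated points. It is $P$-invariant, so $f\in\LC(P,\bbZ/p)$. Finally $\delta(f)=\xi$, since the two agree on every $X\geq E_0$.

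\smallbreak
\noindent\textit{The kernel}\,: Constants are killed by~$\delta$, because they come from~$T(P)$. Conversely, if $\delta(f)=0$, then $f$ is constant on each~$X$. Every component of $\calA_{\geq2}(P)$ contains some $E\geq Z$ of rank two. The group $EE_0$ is either elementary abelian or one of the~$X$. In both cases $f(E)=f(E_0)$.
\end{proof}

\begin{Thm}[Brauer groups of finite groups]
\label{main-thm}
Let $p$ be odd and let $G$ have noncyclic Sylow $p$-subgroups. Then $\Br(G)\to\Brc(G)$ is injective, and its cokernel is a finite $p$-group. Hence $\Br(G)\simeq\bbZ^{b(G)}\oplus F$, where $F$, the torsion subgroup of $\Brc(G)$, is finite of order prime to~$p$. If no maximal elementary abelian $p$-subgroup has rank two, then $F\simeq H^2(\Orb(G),k^\times)$.
\end{Thm}

\begin{proof}
As $p$ is odd, $G$ has rank at least two. By Theorem~\ref{allp-thm} and Lemma~\ref{brc-lem}, only injectivity is left to prove. By~\eqref{main-eq}, we must show that $\delta$ is onto. Lemma~\ref{global-lem} and Proposition~\ref{pi2-prop} give $\pi_{-2}U(G)=\lim_P\pi_{-2}D(P)$, and an exact sequence of presheaves
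$$
0\to C\to\LC(-,\bbZ/p)\to\pi_{-2}D\to0\,.
$$
Here $C(P)$ is $\bbZ/p$ for $P$ noncyclic and zero for $P$ cyclic.

We have $\lim^1C=0$. Indeed, filter $C$ by presheaves concentrated on a single conjugacy class. Their higher limits are the groups $\Lambda^i(N_G(P)/P;\bbZ/p)$ of~\cite{jmo}, which vanish for $i>0$ because the action is trivial~\cite[Prop.\,6.1]{jmo}.

So every $\xi\in\pi_{-2}U(G)$ comes from a $G$-invariant function $\calA_{\geq2}(G)\to\bbZ/p$ which is constant on components. Lift it to such a function~$f$ with integer values. The obstruction to lifting $(\Omega^{2f(E)}k)_E\in\lim^0T$ to the source of~$\delta$ lies in $H^2(\Orb(G),k^\times)$, whose order $m$ is prime to~$p$. Hence $m\xi$ is in the image of~$\delta$. Since $p\xi=0$, so is~$\xi$.
\end{proof}

\begin{Cor}[Brauer groups of $p$-groups]
\label{pgroup-cor}
Let $p$ be odd and let $P\neq1$ be a $p$-group. Then $\Br(P)\simeq\bbZ/2$ if $P$ is cyclic, and $\Br(P)\simeq\bbZ^{b(P)}$ otherwise.
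\end{Cor}

\begin{proof}
The noncyclic case follows from Theorem~\ref{main-thm} and Lemma~\ref{brc-lem}. If $P$ is cyclic, then $D(P)=0$ and $\Brc(P)=0$. So $\Br_0(P)=0$, and $\Br(P)$ injects into the Brauer group of the subgroup of order~$p$. By Theorem~\ref{dade-thm}, the latter is $\bbZ/2$, generated by a class which extends to a circle containing~$P$.
\end{proof}

\begin{Rems}
\label{final-rem}
\begin{enumerate}
\item Let $P$ be extraspecial of order~$p^5$ and exponent~$p$, with center~$Z$. The map $E\mapsto EZ/Z$ is an equivariant homotopy equivalence from $\calA_{\geq2}(P)$ to the Tits building of $\mathrm{Sp}_4(\bbF_p)$, on which $P$ acts trivially. This building is a wedge of $p^4$ circles up to homotopy, so $\Br(P)\simeq\bbZ^{p^4}$.
\smallbreak
\item If $p$ is odd and $G$ has cyclic Sylow $p$-subgroups, then all the $D(P)$ vanish. So $\Br_0(G)=\Brc(G)$. By Theorem~\ref{dade-thm}, this subgroup has index at most two in $\Br(G)$. In particular, for odd~$p$, the group $\Br(G)$ is finitely generated and has no $p$-torsion for every finite group~$G$.
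\end{enumerate}
\end{Rems}

\end{document}
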